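\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}
\usepackage[colorlinks,citecolor=blue]{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\G}{\Gamma}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Out}{\operatorname{Out}}
\newcommand{\Map}{\operatorname{Map}}
\newcommand{\Fix}{\operatorname{Fix}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\PSL}{\operatorname{PSL}_2(\mathbb{C})}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\title[Embeddings between mapping class groups of graphs]{Embeddings between mapping class groups of finite graphs come from coverings}
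\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For $n\ge 8$ and arbitrary $m$, we show that every embedding of a finite index subgroup of $\Out(F_n)$ into $\Out(F_m)$ is obtained by lifting homotopy equivalences to a finite cover of a graph. The same holds for any homomorphism that sends a power of some Nielsen transformation to an element of infinite order. As a consequence, we characterize the ranks $m$ for which $\Out(F_n)$ embeds in $\Out(F_m)$, a problem posed by Bridson--Vogtmann. In particular, $n-1$ must divide $m-1$, and the least such $m>n$ is at least exponential in $n$. We also show that no finite index subgroup of $\Out(F_n)$ embeds in any $\Aut(F_m)$, or in the compactly supported mapping class group of an infinite graph.
\end{abstract}

\maketitle

\section{Introduction}

Throughout, graphs are connected and locally finite. Following Algom-Kfir--Bestvina \cite{AB}, the mapping class group $\Map(\G)$ of a graph $\G$ consists of its proper homotopy equivalences up to proper homotopy. Thus $\Map(\G)=\Out(F_n)$ when $\G$ is finite of rank $n$.

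Dickmann--Hoganson--Kwak \cite{DHK} build homomorphisms into these groups out of proper homotopy equivalences from surfaces to graphs. They ask whether geometrically meaningful homomorphisms exist when there is no such equivalence \cite[Question 1.3]{DHK}. Behind this lies a basic problem: when does an embedding into the mapping class group of a graph have to come from a map of spaces? We treat the case in which the source and the target are both mapping class groups of finite graphs.

Here the known embeddings come from covering spaces. Identify $F_n$ with its group of inner automorphisms. Let $G<\Aut(F_n)$ have finite index, let $\Lambda$ be its image in $\Out(F_n)$, and put $K=G\cap F_n$. Restricting automorphisms to $K$ gives a homomorphism
\[
\Lambda=G/K\longrightarrow \Out(K)\cong\Out(F_m),\qquad m=[F_n:K](n-1)+1,
\]
where the last identification comes from any isomorphism $K\cong F_m$. We call this a \textbf{covering homomorphism}. It is injective because roots in free groups are unique. We show that there are no other embeddings.

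\begin{theorem}\label{thm:main}
Let $n\ge 8$, let $m$ be arbitrary, and let $\Lambda<\Out(F_n)$ have finite index. A homomorphism $\Lambda\to\Out(F_m)$ is injective if and only if it is a covering homomorphism.
\end{theorem}

The proof reconstructs the cover. Sliding one end of an edge around a subgraph gives a copy of a free factor $A<F_n$ inside $\Out(F_n)$. We show that its image in $\Out(F_m)$ is described by finitely many homomorphisms from finite index subgroups of $A$ to $F_m$. The nondegenerate ones behave like the sheets of a cover over the subgraph, and we glue them as $A$ varies. A count modulo $n-1$ then shows that the resulting cover accounts for all of $F_m$.

\textbf{More general homomorphisms.} A \emph{Nielsen transformation} is an automorphism that, for some basis, replaces one basis element $x$ by its product $xa$ with another and fixes the rest. We use the same name for its outer class. Injectivity is needed on only one of these.

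\begin{theorem}\label{thm:nielsen}
Let $n\ge 8$, let $\Lambda<\Out(F_n)$ have finite index, and let $\rho:\Lambda\to\Out(F_m)$ be a homomorphism. Then either $\rho$ is a covering homomorphism, or $\ker\rho$ contains a positive power of every Nielsen transformation.
\end{theorem}

The group $\Aut(F_n)$, which is the mapping class group of a finite graph with a ray attached, has further actions, such as the diagonal action on $F_n*F_n$. We still find a cover inside each of them.

\begin{theorem}\label{thm:aut}
Let $n\ge8$, and let $\rho$ be a homomorphism from a finite index subgroup of $\Aut(F_n)$ to $\Out(F_m)$ that sends a power of some Nielsen transformation to an element of infinite order. Then there are a finite index subgroup $K<F_n$ and an injective homomorphism $\iota:K\to F_m$ with the following property. For every $\Phi$ in some finite index subgroup of $\Aut(F_n)$, the class $\rho(\Phi)$ has a representative $\Psi$ with $\Psi\circ\iota=\iota\circ\Phi$.
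\end{theorem}

\textbf{Which ranks occur.} Bridson--Vogtmann \cite{BV06} ask for which $m$ the group $\Out(F_n)$ embeds in $\Out(F_m)$, how small such an $m>n$ can be, and whether all sufficiently large $m$ occur. We obtain the following criterion, which gives a negative answer to the last question.

\begin{corollary}\label{cor:ranks}
Let $n\ge 8$.
\begin{enumerate}
\item Some finite index subgroup of $\Out(F_n)$ embeds in $\Out(F_m)$ if and only if $m=d(n-1)+1$ for an integer $d\ge1$.
\item The group $\Out(F_n)$ itself embeds if and only if, in addition, $\Aut(F_n)$ has a subgroup of index $d$ that surjects onto $\Out(F_n)$.
\item There is an absolute constant $c>1$ such that if $\Out(F_n)$ embeds in $\Out(F_m)$ and $m\neq n$, then $m\ge c^n$.
\end{enumerate}
\end{corollary}

For an infinite graph $\G$, let $\Map_c(\G)$ be the group of compactly supported mapping classes. The maps of \cite{DHK} place mapping class groups of compact surfaces with boundary inside such groups. There is no counterpart for finite graphs.

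\begin{corollary}\label{cor:infinite}
For $n\ge8$, no finite index subgroup of $\Out(F_n)$ embeds in $\Aut(F_m)$ for any $m$, or in $\Map_c(\G)$ for any infinite graph $\G$.
\end{corollary}

Our methods do not cover $n\le 7$, or homomorphisms from mapping class groups of surfaces. They also leave the next two questions open. Regarding the first, quotients of $\Out(F_n)$ by powers of Nielsen transformations can be infinite \cite{MP}.

\begin{question}
In the second case of Theorem~\ref{thm:nielsen}, must $\rho$ have finite image?
\end{question}

\begin{question}
Let $p$ be the least prime not dividing $n-1$. Is $p^n$ the least $d>1$ in Corollary~\ref{cor:ranks}(2)?
\end{question}

\textbf{Rigidity theory.} We now place these results among earlier ones. For $m=n$, Theorem~\ref{thm:main} is due to Farb--Handel \cite{FaH}, who prove it for all $n\ge 4$. Horbez--Wade \cite{HW} gave another approach to commensurations, which includes $n=3$.

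For $m\ne n$, earlier restrictions concern the whole group $\Out(F_n)$ and rely on its torsion. Bridson--Vogtmann showed that homomorphisms have finite image for $m<n$ \cite{BV03}, and for $n<m\le 2n-2$ when $n>8$ \cite{BV12}. Kielak \cite{Kie} extended this to a range quadratic in $n$. In the other direction, Bogopol'skii--Puga \cite{BP} and Bridson--Vogtmann \cite{BV12} constructed covering homomorphisms on all of $\Out(F_n)$, with $d=r^n$ and $r$ coprime to $n-1$. For the parallel theory of surfaces, see the covering constructions of Aramayona--Leininger--Souto \cite{ALS}, and the classifications in bounded ranges of genus by Aramayona--Souto \cite{AS} and De Pool \cite{DP}.

Several of our steps have precedents. Constraining the image of a twist through the abelianization of its centralizer is an idea of Bridson \cite{Bri10,Bri11}; see also Rodenhausen--Wade \cite{RW}. Groups of twists about free splittings are central to \cite{HW}. For a single automorphism, the tree of Section~\ref{sec:linear} is a variant of the Dehn twist splittings of Cohen--Lustig \cite{CL} and Krsti\'c--Lustig--Vogtmann \cite{KLV}. Lemma~\ref{lem:cyclic} is a partial dual to a theorem of Farb--Hensel \cite{FHe}. Finally, $n-1$ already appears as an obstruction in \cite{BV12}.

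\textbf{Outline.} Section~\ref{sec:prelim} collects facts on free groups and on growth. In Section~\ref{sec:linear}, we associate a canonical tree to a group of linearly growing outer automorphisms. In Section~\ref{sec:sheets}, we apply this to groups of slides and introduce sheets. We glue the sheets in Section~\ref{sec:gluing}, which proves Theorem~\ref{thm:aut}. The remaining results are proved in Section~\ref{sec:cover}.

\tableofcontents

\section{Preliminaries}\label{sec:prelim}

Throughout, $E$ is a nonabelian free group of finite rank, $|\cdot|$ is word length in some basis, and $\ad(\gamma)$ is the automorphism $y\mapsto\gamma y\gamma^{-1}$.

\subsection{Words in homomorphisms}

Roots in $E$ are unique, and the centralizer of a nontrivial element is the maximal cyclic subgroup containing it. We use two consequences without comment. Homomorphisms to $E$ that agree on a finite index subgroup are equal. Representatives of one outer automorphism that agree on a nonabelian subgroup are equal.

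The cancellation between powers of two noncommuting elements is bounded independently of the exponents. This gives the following form of Baumslag's lemma \cite{Bau}.

\begin{fact}\label{fact:powers}
Let $z_1,\dots,z_p\in E$ be nontrivial, with no two consecutive ones commuting. Then $z_1^N\cdots z_p^N\neq1$ for all large $N$. If also $z_p$ does not commute with $\gamma z_1\gamma^{-1}$, then the length of $\prod_{j=0}^{N-1}(z_1^j\cdots z_p^j\gamma)$ grows quadratically in $N$.
\end{fact}

Let $H$ be a group. We call a homomorphism $H\to E$ \emph{nonabelian} if its image is. Two nontrivial homomorphisms are \emph{independent} if they are distinct and their images do not lie in a common cyclic subgroup. Suppose $\iota_1,\dots,\iota_p$ are nontrivial and consecutive ones are independent. An element $h\in H$ is \emph{generic} for this sequence if the elements $\iota_j(h)$ are nontrivial and no two consecutive ones commute. Positive powers of generic elements are generic.

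\begin{lemma}\label{lem:generic}
Generic elements exist. If $g$ is generic and $h_0\in H$, then $h_0^Ngh_0^N$ is generic for infinitely many $N>0$.
\end{lemma}

\begin{proof}
Embed $E$ in $\PSL$. Let $\mathbf M$ be the identity component of the Zariski closure of the image of $H$ in $\PSL^p$, and let $H_0<H$ be its preimage, which has finite index. Genericity consists of finitely many Zariski open conditions. As $\mathbf M$ is irreducible, it suffices to satisfy each one separately on $\mathbf M$. This is clear for $\iota_j(h)\ne1$, so consider an independent pair $\iota,\kappa$.

If $\kappa$ takes values in a maximal cyclic subgroup $Z$, choose $h\in H_0$ outside the two proper subgroups $H_0\cap\ker\kappa$ and $H_0\cap\iota^{-1}(Z)$. If both are nonabelian, then by Goursat's lemma the image of $\mathbf M$ in $\PSL^2$ is either everything or the graph of conjugation by some $t$. In the second case $t\ne1$, since $\iota\ne\kappa$. A parabolic whose fixed point is moved by $t$ does not commute with its conjugate by $t$. This proves existence.

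For the second statement, every tail of the sequence $h_0^N$ has image whose Zariski closure is a group, and so contains the identity. Genericity of $ugu$ is an open condition on $u$ that holds at the identity.
\end{proof}

\begin{corollary}\label{cor:free}
Under pointwise multiplication, the homomorphisms $H\to E$ generate a free product. Its factors are one infinite cyclic group for each nonabelian homomorphism, and the group $\operatorname{Hom}(H,Z)$ for each maximal cyclic subgroup $Z<E$.
\end{corollary}

\begin{proof}
Evaluate a nonempty reduced word at a large power of a generic element, and apply Fact~\ref{fact:powers}.
\end{proof}

Note that a reduced word stays reduced on restriction to a finite index subgroup of $H$.

\subsection{Growth}

An automorphism $\Phi$ is \emph{linear} if $|\Phi^N(y)|=O(N)$ for every $y\in E$. An outer automorphism \emph{grows at most linearly} if the same holds for cyclically reduced lengths of conjugacy classes. Such an outer automorphism may have representatives that are not linear.

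\begin{lemma}\label{lem:overlap}
Suppose $\Phi$ is linear and $\Psi^N=\ad(\gamma_N)\Phi^N$ for all $N>0$. If $|\Psi^N(y)|$ and $|\Psi^N(y')|$ are $O(N)$ for two noncommuting elements $y,y'$, then $|\gamma_N|=O(N)$. In particular $\Psi$ is linear.
\end{lemma}

\begin{proof}
In the Cayley tree, $\Phi^N(y)$ and $\Phi^N(y')$ move both $1$ and $\gamma_N^{-1}$ a distance $O(N)$. So their axes overlap in a segment of length at least $|\gamma_N|-O(N)$. As these elements do not commute, the overlap is at most the sum of their translation lengths, which is $O(N)$.
\end{proof}

An outer automorphism is \emph{UPG} if it grows polynomially and is unipotent on $H_1(E;\Z)$. A polynomially growing class that is trivial on $H_1(E;\Z/3)$ is UPG. Restrictions of UPG classes to invariant free factors are UPG. A representative of a UPG class never inverts a nontrivial element, since it is unipotent on the lower central quotients of $E$.

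We need two results of Bestvina--Feighn--Handel and one of Feighn--Handel.

\begin{fact}[{\cite[Section 3]{BFH1}}]\label{fact:lam}
If $\phi\in\Out(E)$ does not grow polynomially, then its set of attracting laminations is finite and nonempty, and is permuted by the centralizer of $\phi$. The stabilizer of each has a homomorphism to $\R$ that is nonzero on a power of $\phi$.
\end{fact}

\begin{fact}[Kolchin theorem, \cite{BFH2}]\label{fact:kolchin}
A finitely generated subgroup of $\Out(E)$ consisting of UPG elements preserves a nontrivial one-edge free splitting of $E$, together with an orientation of its edge.
\end{fact}

\begin{fact}[{\cite{FH11}, \cite[Section 3]{FH19}}]\label{fact:ct}
A UPG class $\phi$ is represented by a homotopy equivalence $f$ of a finite graph, fixing all vertices, with the following properties. Here $f_\#$ denotes the tightened image of a path.
\begin{enumerate}
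\item The edges are ordered and $f(e)=eu_e$, where $u_e$ is a possibly trivial closed path in the lower edges. The ray $e\,u_e\,f_\#(u_e)\,f^2_\#(u_e)\cdots$ has no cancellation.
\item Each $u_e$ is either fixed by $f_\#$ or not periodic. In the second case, the lifts of the ray end at an $E$-orbit of points of $\partial E$ with trivial stabilizers, called an \emph{eigenray}.
\item The finite set of eigenrays depends only on $\phi$, and is permuted by its centralizer.
\end{enumerate}
\end{fact}

\section{Groups of linearly growing automorphisms}\label{sec:linear}

Let $H$ be a finitely generated group, and let $\theta:H\to\Out(E)$ be a homomorphism whose values are UPG. In this section we show that if these values grow at most linearly, then $\theta$ is described by words in finitely many homomorphisms $H\to E$ and their conjugates.

\subsection{The forest of lifts}

A \textbf{lift} is a homomorphism $s:H\to\Aut(E)$ inducing $\theta$. It is \emph{linear} if every $s(h)$ is. The group $E$ acts on lifts by conjugation, and the stabilizer of $s$ is the subgroup $\Fix(s)$ of elements fixed by all of $s(H)$. For lifts $s,s'$, define a function $c(s,s'):H\to E$ by $s(h)=\ad(c(s,s')(h))\,s'(h)$. Then
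\begin{equation}\label{eq:c}
c(s,s'')=c(s,s')\,c(s',s''),\qquad c(s,\gamma s)(h)=s(h)(\gamma)\,\gamma^{-1}.
\end{equation}
If $c(s,s')$ takes values in $\Fix(s')$, then it is a homomorphism.

\begin{definition}
The vertices of $\cL(\theta)$ are the lifts and the maximal cyclic subgroups of $E$. There are two kinds of edges:
\begin{itemize}
\item an oriented edge from $s$ to $s'$, with \textbf{label} $c(s,s')$, whenever $c(s,s')$ takes values in $\Fix(s')$ and is nonabelian;
\item an edge between $s$ and $Z$ whenever $Z<\Fix(s)$.
\end{itemize}
If $s\ne s'$ are both adjacent to $Z$, then $c(s,s')$ is a nontrivial homomorphism to $Z$, which we call the label of the path $s,Z,s'$. A \textbf{step} is such a path, or an oriented edge traversed in either direction.
\end{definition}

Whenever $c(s,s')$ takes values in $\Fix(s')$, the lifts $s$ and $s'$ are equal or one step apart.

\begin{lemma}\label{lem:forest}
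The complex $\cL(\theta)$ is a forest. If $s,s'$ lie in one component, then the labels along the geodesic from $s$ to $s'$, inverted on edges traversed backwards, spell the reduced word for $c(s,s')$ in the free product of Corollary~\ref{cor:free}.
\end{lemma}

\begin{proof}
An oriented edge is determined by its label, since its terminal vertex is the only lift fixing the image of the label. So consecutive steps of a path without backtracking have independent labels. By \eqref{eq:c}, such a path from $s$ to $s'$ spells a reduced word for $c(s,s')$. If the path is nontrivial, then $c(s,s')\neq1$ and so $s\ne s'$.
\end{proof}

Suppose $\alpha\in\Aut(H)$ and $\Psi\in\Aut(E)$ satisfy $\theta(\alpha(h))=[\Psi]\theta(h)[\Psi]^{-1}$ for all $h$. Then the pair $(\alpha,\Psi)$ acts on $\cL(\theta)$, sending a lift $u$ to $h\mapsto\Psi u(\alpha^{-1}h)\Psi^{-1}$ and a subgroup $Z$ to $\Psi(Z)$. It sends a label $\iota$ to $\Psi\iota\alpha^{-1}$.

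In particular, each lift $s$ gives an action of $H$ without inversions through the pairs $(\ad(h),s(h))$. We call this the \emph{$s$-action}. In it, $h$ sends a lift $u$ to its translate by $c(s,u)(h)\in E$. So the $s$-action preserves every $E$-invariant component.

\begin{lemma}\label{lem:linear}
Suppose $\cL(\theta)$ has an $E$-invariant component $\cT$. For a lift $s$, the following are equivalent:
\begin{enumerate}
\item $s$ lies in $\cT$;
\item $s$ is linear;
\item the $s$-action fixes a vertex of $\cT$.
\end{enumerate}
\end{lemma}

\begin{proof}
Assume (1). By \eqref{eq:c}, the element $s(h^N)(\gamma)\gamma^{-1}$ is a fixed word in homomorphisms evaluated at $h^N$. This gives (2).

Assume (3). If the fixed vertex is a lift $u$, then $c(s,u)$ takes values in $\Fix(u)$. If it is a cyclic subgroup $Z$, then $Z<\Fix(s)$, as no $s(h)$ inverts $Z$. Either way (1) holds.

We prove that (2) implies (3) first for $H=\Z$, where lifts are just automorphisms. Suppose $\Psi=s(1)$ is hyperbolic on $\cT$. Let $\Phi$ be a lift on its axis, and write $\Psi=\ad(\gamma)\Phi$. The geodesic from $\Phi$ to its translate by $\gamma$ passes through cyclic subgroups $Z_1,\dots,Z_p$, so
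\[
\Phi^j(\gamma)=z_1^j\cdots z_p^j\,\gamma,\qquad 1\ne z_i\in Z_i .
\]
The next cyclic subgroup on the axis is $\Psi(Z_1)=\gamma Z_1\gamma^{-1}$, which therefore differs from $Z_p$. Now $\Psi^N=\ad(\gamma_N)\Phi^N$ with $\gamma_N=\gamma\Phi(\gamma)\cdots\Phi^{N-1}(\gamma)$, and $|\gamma_N|$ grows quadratically by Fact~\ref{fact:powers}. By Lemma~\ref{lem:overlap}, $\Psi$ is not linear.

Now let $H$ be arbitrary, and suppose (3) fails. As $H$ is finitely generated, some $h_0$ is hyperbolic in the $s$-action. Let $I$ consist of three consecutive steps of its axis, and let $g$ be generic for their labels. Replacing $g$ by $g^2$ if necessary, we may assume that $g$ does not send the attracting end of $h_0$ to the repelling end. Then for large $N$, the element $h=h_0^Ngh_0^N$ is hyperbolic and its axis contains $I$. By Lemma~\ref{lem:generic}, we can choose $N$ so that $h$ is also generic.

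Assign to each step of the axis of $h$ the value of its label at $h$. This value fixes one of the two lifts bounding the step. A nontrivial element of a maximal cyclic subgroup $Z$ fixes only the lifts adjacent to $Z$. Hence the steps with values in $Z\setminus\{1\}$ lie in one block of consecutive steps, all with values in $Z$. By genericity, the value of the middle step of $I$ is the only nontrivial value in its maximal cyclic subgroup. The same is true for each translate of this step by a power of $h$.

Pull $\theta$ back along the map $\Z\to H$ sending $1$ to $h$. The lifts in $\cT$ pull back into a single $E$-invariant component $\cT_h$ of the new forest. Let $u$ be a lift on the axis of $h$. When we pull back the word for $c(u,h^ju)$, each translate of the middle step contributes the only letter from its free factor, so these letters survive reduction. Thus the length of the reduced word tends to infinity with $j$, and $s(h)$ has unbounded orbits on $\cT_h$. By the case $H=\Z$, the automorphism $s(h)$ is not linear.
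\end{proof}

\begin{proposition}\label{prop:tree}
If every $\theta(h)$ grows at most linearly, then $\cL(\theta)$ has a unique $E$-invariant component $\cT(\theta)$. The lifts in it are exactly the linear lifts.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:linear}, we only need existence. We induct on the rank of $E$. Let $S$ be the Bass--Serre tree of the splitting from Fact~\ref{fact:kolchin}. For each edge $e$ of $S$, there is a unique lift $s_e$ whose action on $S$ fixes $e$, and $\gamma s_e=s_{\gamma e}$. So it suffices to show that $s_e$ and $s_{e'}$ lie in one component when $e$ and $e'$ share a vertex.

The stabilizer $L$ of this vertex is a nontrivial proper free factor. If $L$ is cyclic, then both lifts are adjacent to $L$. Otherwise, they restrict to lifts of the induced homomorphism $\theta_L:H\to\Out(L)$.

These restrictions are linear. Indeed, let $L'$ stabilize the other endpoint of $e$, and take nontrivial $y\in L$ and $y'\in L'$. The automorphism $s_e(h)$ preserves $L$ and $L'$. So the cyclically reduced length of $s_e(h)^N(yy')$ in $L*L'$ is at least the length of $s_e(h)^N(y)$ in $L$. The former is $O(N)$, because finitely generated subgroups of $E$ are undistorted.

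By induction, the two restrictions are joined by a path in $\cL(\theta_L)$. Each lift of $\theta_L$ extends uniquely to a lift of $\theta$, and this takes steps to steps. We obtain a path from $s_e$ to $s_{e'}$.
\end{proof}

Let $T(\theta)\subset\cT(\theta)$ be the minimal $E$-invariant subtree. It has finitely many orbits of edges, as $E$ is finitely generated. A vertex $Z$ has finite valence in $T(\theta)$, because its stabilizer $Z$ fixes all incident edges. Therefore \emph{the steps of $T(\theta)$ have only finitely many labels up to conjugation in $E$.}

For a finite index subgroup $H'<H$, restriction embeds $\cT(\theta)$ in $\cT(\theta|_{H'})$ by Lemma~\ref{lem:forest}. So it identifies the two minimal subtrees, and we may shrink $H$ freely.

\subsection{Centralizers}

The next proposition is how we will verify the hypothesis of Proposition~\ref{prop:tree}.

\begin{proposition}\label{prop:centralizer}
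If $\phi\in\Out(E)$ grows faster than linearly, then some finite index subgroup of its centralizer has a homomorphism to $\R$ that is nonzero on a power of $\phi$.
\end{proposition}

\begin{proof}
By Fact~\ref{fact:lam}, and after passing to a power, we may assume $\phi$ is UPG. Take $f$ as in Fact~\ref{fact:ct}. As the growth is faster than linear, there is a lowest edge $e$ for which $u=u_e$ is not fixed by $f_\#$. Let $\xi\in\partial E$ represent its eigenray.

A finite index subgroup $C$ of the centralizer, containing $\phi$, preserves this eigenray. Each element of $C$ has a unique representative fixing $\xi$, so we may regard $C$ as a subgroup of $\Aut(E)$. Let $\Phi$ be the central element representing $\phi$. The group $C$ preserves the smallest free factor $L$ with $\xi\in\partial L$. This factor is nonabelian, since $\xi$ has trivial stabilizer in $E$.

Let $\Delta$ be the component containing $u$ of the union of the edges below $e$. Identify $\pi_1(\Delta)$ with the corresponding free factor whose boundary contains $\xi$, so that $L<\pi_1(\Delta)$. On $\pi_1(\Delta)$, the automorphism $f_*$ is linear by the choice of $e$, and
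\[
\Phi^N=\ad(\gamma_N)f_*^N,\qquad \gamma_N=u\,f_\#(u)\cdots f_\#^{N-1}(u).
\]
The paths $f^j_\#(u)$ are distinct and there is no cancellation, so $|\gamma_N|/N\to\infty$. By Lemma~\ref{lem:overlap}, $\Phi|_L$ is not linear, although its outer class grows at most linearly.

By Proposition~\ref{prop:tree} and Lemma~\ref{lem:linear}, $\Phi|_L$ is hyperbolic on the tree of linear representatives of its outer class. The group $C$ acts on this tree and commutes with $\Phi$. Signed translation along the axis of $\Phi$ is the required homomorphism.
\end{proof}

\section{Slides and sheets}\label{sec:sheets}

From now on, $F=F_n$ with $n\ge8$, and $\rho$ is a homomorphism from a finite index subgroup of $\Aut(F)$ to $\Out(E)$. A statement holds for \emph{almost all} elements of a group if it holds on a finite index subgroup.

Let $X$ be a basis of $F$. A \emph{letter} is an element of $X^{\pm1}$, and a \emph{standard factor} is a subgroup $A$ generated by a subset of $X$. We regard $\Aut(A)$ as the subgroup of $\Aut(F)$ that preserves $A$ and fixes the other basis elements.

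\subsection{Slides}

For a letter $x$ and an element $b$ not involving $x^{\pm1}$, the \textbf{slide} $R_x(b)$ sends $x$ to $xb$ and fixes the letters other than $x^{\pm 1}$. The map $b\mapsto R_x(b)$ is a homomorphism. If $x^{\epsilon_1},\dots,x^{\epsilon_p}$ are the occurrences of $x^{\pm1}$ in a reduced word $w$, then
\begin{equation}\label{eq:slide}
R_x(b)(w)=\prod_{j=1}^p(w_jbw_j^{-1})^{\epsilon_j}\cdot w .
\end{equation}
Here $w_j$ is the prefix of $w$ ending just after the $j$th occurrence if $\epsilon_j=1$, and just before it if $\epsilon_j=-1$.

\begin{lemma}\label{lem:slides}
Let $A$ be a standard factor of rank at most $n-3$, and let $x\notin A$ be a letter. Then $\rho(R_x(b))$ grows at most linearly for every $b\in A$ for which it is defined.
\end{lemma}

\begin{proof}
We may assume $x\in X$. Choose two more basis elements $y,z\notin A$, and put $\alpha=R_x(b)$, $\beta=R_y(b)$, $\delta=R_z(b)$. These commute, and permutations of $x,y,z$ permute them. Writing $C(\cdot)$ for centralizers in $\Aut(F)$, we get
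\[
[\alpha\beta]=2[\alpha]\ \text{ in }H_1(C(\alpha\beta)),\qquad
[\alpha\beta\delta]=3[\alpha]\ \text{ in }H_1(C(\alpha\beta\delta)).
\]
The automorphism $z\mapsto zy^{-1}$ commutes with $\alpha$ and conjugates $\beta$ to $\beta\delta$. So $[\alpha\beta]=3[\alpha]$ in $H_1(C(\alpha\beta))$ as well, and hence $[\alpha\beta]=0$. In the same way $\alpha$ is conjugate to $\alpha\beta$, so $\alpha$ vanishes in $H_1(C(\alpha))$.

Let $C_0<C(\alpha)$ have finite index, and let $\chi:C_0\to\R$ be a homomorphism. Its transfer to $C(\alpha)$ sends a central element $\alpha^k\in C_0$ to $[C(\alpha):C_0]\,\chi(\alpha^k)$. Thus $\chi(\alpha^k)=0$. If $\rho(\alpha)$ grew faster than linearly, then pulling back the homomorphism of Proposition~\ref{prop:centralizer} would contradict this.
\end{proof}

For $A$ and $x$ as in the lemma, choose a characteristic finite index subgroup $H<A$ on which $\theta=\rho\circ R_x$ is defined and acts trivially on $H_1(E;\Z/3)$. Then Proposition~\ref{prop:tree} applies. We write $T(x,A)$ for the minimal subtree $T(\theta)$.

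\subsection{Sheets}

A \textbf{germ} over a standard factor $A$ is a homomorphism from a finite index subgroup of $A$ to $E$, considered up to shrinking the domain. There are commuting actions of $E$ and $A$ on germs, given by
\[
\gamma\cdot\iota=\ad(\gamma)\circ\iota,\qquad \iota\cdot g=\iota\circ\ad(g).
\]
If $g$ is in the domain of $\iota$, then $\iota\cdot g=\iota(g)\cdot\iota$. A germ \emph{kills} an element if it sends a positive power of that element to $1$.

\begin{definition}
A germ $\iota$ over $A$ is \textbf{equivariant} if, for almost all $\Phi\in\Aut(A)$, the class $\rho(\Phi)$ has a representative $\Psi$ with $\Psi\iota=\iota\Phi$. A \textbf{sheet} is an equivariant germ that kills no primitive element of $A$.
\end{definition}

Both properties pass to smaller standard factors, and both are preserved by the actions of $E$ and $A$. For the action of $g\in A$, this is because $\Phi(g)g^{-1}$ lies in the domain of $\iota$ for almost all $\Phi$.

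\begin{lemma}\label{lem:labels}
Every label of $T(x,A)$ is an equivariant germ.
\end{lemma}

\begin{proof}
For $\Phi\in\Aut(A)$ we have $\Phi R_x(b)\Phi^{-1}=R_x(\Phi(b))$. So if $\Psi$ represents $\rho(\Phi)$, then $(\Phi,\Psi)$ acts on the forest of lifts. It preserves $T(x,A)$ and sends a label $\iota$ to $\Psi\iota\Phi^{-1}$. There are finitely many $E$-orbits of labels, and almost all $\Phi$ fix each of them.
\end{proof}

We now study equivariant germs. The main tool is the following consequence of \eqref{eq:slide}. Write $A=B*\langle x\rangle$ with $B$ standard. If $w$ lies in the domain of a germ $\iota$ over $A$, then for almost all $b\in B$,
\begin{equation}\label{eq:germ}
\iota\big(R_x(b)(w)\big)=\prod_{j=1}^p(\iota\cdot w_j)(b)^{\epsilon_j}\cdot\iota(w).
\end{equation}
When $\iota$ is equivariant and $\iota(w)=1$, the left side is trivial for almost all $b$.

\begin{lemma}\label{lem:cyclic}
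If $A$ has rank at least $3$, then an equivariant germ over $A$ with cyclic image kills every primitive element. In particular, sheets over $A$ are nonabelian.
\end{lemma}

\begin{proof}
Regard the germ as a homomorphism $\chi:K\to\Z$, with $K$ characteristic of finite index in $A$. By equivariance, almost all automorphisms of $A$ preserve $\chi$ up to sign, and so almost all preserve it.

Let $a,x,y$ be part of a basis of $A$. Choose a positive power $b\in K$ of $a$ such that $R_x(b)$ and $R_y(b)$ preserve $\chi$. Define a function on $Q=A/K$ by $\mu(g)=\chi(gbg^{-1})$.

On the Cayley graph of $Q$, consider the $1$-cochain with value $\mu(gx)$ on the $x$-edge from $g$ to $gx$, and value $0$ on all other edges. By \eqref{eq:germ}, it vanishes on loops. So there is a function $f:Q\to\R$ with
\[
\mu(g)=f(g)-f(gx^{-1}),\qquad f(gy)=f(g).
\]
Likewise $\mu(g)=f'(g)-f'(gy^{-1})$ for some $f'$. This second expression gives $\sum_g\mu(g)f(g)=0$, since $f$ is invariant under $y$. The first gives $\sum_g\mu(g)^2=2\sum_g\mu(g)f(g)$. Hence $\mu=0$, and $\chi(b)=0$.
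\end{proof}

\begin{lemma}\label{lem:dichotomy}
Let $A$ have rank at least $4$. An equivariant germ $\iota$ over $A$ either is a sheet or kills every primitive element. A sheet over $A$ is nonabelian on every free factor of rank $2$.
\end{lemma}

\begin{proof}
Write $A=B*\langle x\rangle$ using any basis of $A$. Suppose $\iota(x^pv)=1$, where $p>0$, $v\in B$, and $x^p$ lies in the domain. By \eqref{eq:germ}, the product of the germs $(\iota\cdot x^j)|_B$ for $1\le j\le p$ is trivial. All exponents are positive, so by Corollary~\ref{cor:free} none of these germs is nonabelian. The last one is conjugate to $\iota|_B$. Hence $\iota$ kills every primitive element of $B$, by Lemma~\ref{lem:cyclic}.

Taking $v=1$, we see that if $\iota$ kills one element of a basis, then it kills them all. Any two bases are connected by elementary Nielsen moves, and each move leaves some basis element unchanged. This gives the first statement. If $\iota$ were abelian on a free factor of rank $2$, there would be a relation of the form $\iota(x^pv)=1$. This gives the second.
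\end{proof}

\begin{lemma}\label{lem:unique}
Two sheets over $A$ that agree on a standard factor of rank at least $3$ are equal.
\end{lemma}

\begin{proof}
By induction, we may assume that $A$ has a basis $Y$ with $|Y|\ge4$, and that the sheets $\iota,\kappa$ agree on $\langle Y\setminus\{x\}\rangle$. Let $y\in Y\setminus\{x\}$ and $B=\langle Y\setminus\{y\}\rangle$.

For almost all $b\in B$, equivariance of $\iota$ and $\kappa$ provides two representatives of $\rho(R_y(b))$. Both fix the common image of $\langle Y\setminus\{x,y\}\rangle$, which is nonabelian by Lemma~\ref{lem:dichotomy}, so they coincide. Apply this representative to $\iota(y^k)=\kappa(y^k)$ for a suitable $k>0$. By \eqref{eq:germ},
\[
\prod_{j=1}^k(\iota\cdot y^j)|_B=\prod_{j=1}^k(\kappa\cdot y^j)|_B .
\]
Both sides are positive words in nonabelian germs, so their last letters agree. Hence $\iota|_B=\kappa|_B$.

Thus agreement on one corank one factor of a basis implies agreement on all of them. An elementary Nielsen move preserves one such factor, so $\iota$ and $\kappa$ agree on every proper free factor of $A$. Now let $g$ lie in both domains. The germs agree on $B$ and on $gBg^{-1}$, so $\kappa(g)^{-1}\iota(g)$ centralizes the image of $\iota|_B$. It is therefore trivial.
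\end{proof}

\begin{lemma}\label{lem:freeaction}
If $A$ has rank at least $4$, then it acts freely on the sheets over $A$. In particular, these sheets are injective.
\end{lemma}

\begin{proof}
Otherwise, let $w\ne1$ be a shortest element fixing some sheet $\iota$. Then $w$ is cyclically reduced. If $w^k$ lies in the domain, then $\iota(w^k)$ centralizes the image of $\iota$, so $\iota(w^k)=1$.

Let $x$ occur in $w$, and apply \eqref{eq:germ} to $w^k$. We get a nonempty word in nonabelian germs over $B$ that is trivial. So for some $j$, we have $\epsilon_{j+1}=-\epsilon_j$, and $\iota\cdot w_j$ agrees with $\iota\cdot w_{j+1}$ on $B$. By Lemma~\ref{lem:unique}, the element $w_j^{-1}w_{j+1}$ fixes the sheet $\iota\cdot w_j$. This element is $v$ or $x^{-1}vx$, where $v\neq 1$ is the subword between the two occurrences of $x^{\pm1}$. Hence $v$ fixes a sheet and is shorter than $w$, a contradiction.
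\end{proof}

\section{Gluing sheets}\label{sec:gluing}

In this section we assemble sheets over small factors into sheets over $F$. The argument has three parts:
\begin{enumerate}
\item a sheet over $A*\langle x\rangle$ restricts to a label of $T(x,A)$;
\item such labels extend to larger factors, so that sheets over small factors extend uniquely;
\item the actions of the factors on their sheets combine into an action of $F$.
\end{enumerate}

\begin{lemma}\label{lem:visible}
Let $A$ be a standard factor with $3\le\operatorname{rank}A\le n-3$, let $x\notin A$ be a letter, and let $\iota$ be a sheet over $A*\langle x\rangle$. For almost all $b\in A$, let $s(b)$ be the representative of $\rho(R_x(b))$ with $s(b)\iota=\iota R_x(b)$. Let $x^k$ lie in the domain of $\iota$, where $k>0$. Then $\iota(x^k)$ is hyperbolic on $T(x,A)$. Its axis contains $s$, and consists of oriented edges with labels $(\iota\cdot x^j)|_A$ for $j\in\Z$.
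\end{lemma}

\begin{proof}
The representative $s(b)$ is unique, so $s$ is a lift. It fixes the nonabelian image of $\iota|_A$. Since linear lifts exist, Lemma~\ref{lem:overlap} shows that $s$ is linear. Put $\gamma=\iota(x^k)$. By \eqref{eq:c} and \eqref{eq:germ},
\[
c(s,\gamma^Ns)=\prod_{j=1}^{kN}(\iota\cdot x^j)|_A\qquad(N>0).
\]
This is a positive word in nonabelian germs, so by Lemma~\ref{lem:forest} it spells the geodesic from $s$ to $\gamma^Ns$. The length of this geodesic is $kN$. Hence $\gamma$ is hyperbolic and $s$ lies on its axis, which has the stated labels. Finally, every axis lies in the minimal subtree.
\end{proof}

Write $\Sigma_A$ for the set of sheets over $A$.

\begin{lemma}\label{lem:extend}
Let $B$ be a standard factor of rank $3$. For standard factors $A>B$ of rank $4$ or $5$, the restriction maps $\Sigma_A\to\Sigma_B$ are injective, and they all have the same image $\Omega_B$. The group $E$ acts freely on $\Omega_B$ with finitely many orbits.
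\end{lemma}

\begin{proof}
Injectivity is Lemma~\ref{lem:unique}. Note that $T(x,A)$ is defined for each letter $x\notin A$, because $5\le n-3$.

We claim that if $x\notin A$ and a sheet $\iota$ is the label of an edge of $T(x,B)$, then $\iota$ extends to a sheet over $A$. Take a lift $s$ in $T(x,A)$. The geodesics between the $E$-translates of $s|_B$ cover $T(x,B)$. So $\iota$ occurs in the reduced word for $c(\gamma s,\gamma's)|_B$, for some $\gamma,\gamma'\in E$. But $c(\gamma s,\gamma's)$ is a word in labels of $T(x,A)$. By Corollary~\ref{cor:free}, one of these labels restricts to $\iota$. That label is a sheet by Lemmas~\ref{lem:labels} and~\ref{lem:dichotomy}, which proves the claim.

Now suppose $\iota\in\Sigma_B$ extends to a sheet over $B*\langle x\rangle$ for some basis element $x\notin B$, and let $A$ be given. Choose a basis element $y\neq x$ outside $A$. By Lemma~\ref{lem:visible}, $\iota$ is a label of $T(x,B)$, so it extends to $B*\langle y\rangle$. It is therefore a label of $T(y,B)$, so it extends to $A$. Thus the images coincide. They consist of nonabelian labels of $T(x,B)$, which gives the last statement.
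\end{proof}

\begin{proposition}\label{prop:global}
There is a set $\Sigma$ of sheets over $F$, invariant under $E$ and $F$, such that:
\begin{enumerate}
\item $E$ has finitely many orbits on $\Sigma$;
\item for every basis and every standard factor $A$ of rank $4$, restriction is a bijection $\Sigma\to\Sigma_A$;
\item if $\Phi$ is in the domain of $\rho$ and $\Psi$ represents $\rho(\Phi)$, then $\Psi\Sigma\Phi^{-1}=\Sigma$.
\end{enumerate}
If $\rho$ sends a power of some Nielsen transformation to an element of infinite order, then $\Sigma$ is nonempty.
\end{proposition}

\begin{proof}
Fix a basis $X$ and a standard factor $B$ of rank $3$. Each standard factor $A>B$ of rank $4$ or $5$ acts on $\Sigma_A$, and hence on $\Omega_B$. These actions are compatible with inclusions of factors. As $F$ is free on $X$, they extend to a right action of $F$ on $\Omega_B$, which commutes with $E$.

For $\omega\in\Omega_B$, the subgroup of $F$ preserving the orbit $E\cdot\omega$ has finite index. On this subgroup, define a homomorphism $\iota_\omega$ by
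\[
\omega\cdot g=\iota_\omega(g)\cdot\omega .
\]
The restriction of $\iota_\omega$ to each $A$ as above is the sheet extending $\omega$. The map $\omega\mapsto\iota_\omega$ is thus injective, and it respects the actions of $E$ and $F$. Let $\Sigma(X,B)$ be its image.

We show that $\Sigma(X,B)$ does not depend on $(X,B)$. First suppose that $B$ and $B'$ lie in a standard factor $A$ of rank $4$. Then $\Omega_B$ and $\Omega_{B'}$ are both identified with $\Sigma_A$. Under either identification, a basis element $x$ acts through its action on $\Sigma_{\langle A,x\rangle}$. So $\Sigma(X,B)=\Sigma(X,B')$. Repeating this, we see that $\Sigma(X,B)$ is independent of $B$.

Next suppose that $X'$ differs from $X$ by an elementary Nielsen move. Choose $B$ to contain the letters involved. The standard factors $A>B$ and the subgroups $\Aut(A)<\Aut(F)$ are the same for both bases, so $\Sigma(X,B)=\Sigma(X',B)$.

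Call the common set $\Sigma$. Properties (1) and (2) hold by construction. For (3), transporting the construction by $(\Phi,\Psi)$ gives $\Psi\Sigma(X,B)\Phi^{-1}=\Sigma(\Phi X,\Phi B)$. By (1) and (3), the elements of $\Sigma$ are equivariant over $F$. They are sheets by (2) and Lemma~\ref{lem:dichotomy}.

Finally, suppose that in some basis a power of the Nielsen transformation $R_x(a)$ has image of infinite order. Let $A$ be a standard factor of rank $4$ containing $a$ but not $x$. By \eqref{eq:c}, some label of $T(x,A)$ does not kill $a$. This label is a sheet by Lemmas~\ref{lem:labels} and~\ref{lem:dichotomy}, so $\Sigma\ne\varnothing$.
\end{proof}

Theorem~\ref{thm:aut} follows from Proposition~\ref{prop:global} and Lemma~\ref{lem:freeaction}.

\section{The covering homomorphism}\label{sec:cover}

We now assume that $\rho$ comes from a finite index subgroup $\Lambda<\Out(F)$. That is, its domain is the preimage of $\Lambda$ in $\Aut(F)$, and it is trivial on inner automorphisms. The next proposition is where this matters. For the diagonal action of $\Aut(F)$ on $F*F$, the two factors give sheets in different $F$-orbits.

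\begin{proposition}\label{prop:transitive}
Any two elements of $\Sigma$ lie in the same $F$-orbit.
\end{proposition}

\begin{proof}
Suppose that $\iota,\kappa\in\Sigma$ and that $\kappa$ is not in the orbit $O=\iota\cdot F$.

By Proposition~\ref{prop:global}, there is a finite index subgroup of $\Aut(F)$ on which every $\mu\in\Sigma$ determines a lift $s_\mu$ of $\rho$, by the rule $s_\mu(\Phi)\mu=\mu\Phi$. Write $c_{\mu\nu}=c(s_\mu,s_\nu)$, and fix a basis $X$. Below, $N$ ranges over $k\Z$, where $k>0$ is divisible enough for all expressions to be defined. Such a $k$ exists because $\Sigma$ and the sets of labels are finite modulo $E$. For $a\in X$ and $\mu\in\Sigma$, let $\mu_a:k\Z\to E$ be the nontrivial homomorphism $N\mapsto\mu(a^N)$.

\emph{Step 1: counting sheets in $O$.} Suppose $\mu_a$ and $\nu_a$ take values in one cyclic subgroup. Choose a standard factor $A$ of rank $4$ not containing $a$. Then $\mu(a^k)$ and $\nu(a^k)$ have the same axis in $T(a,A)$. By Lemma~\ref{lem:visible}, $\nu$ agrees with some $\mu\cdot a^j$ on $A$, so $\nu=\mu\cdot a^j$. Hence $\mu_a=\nu_a$, and $\mu$ and $\nu$ lie in the same $F$-orbit.

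By Corollary~\ref{cor:free}, the distinct functions $\mu_a$ therefore freely generate a group $W_a$. Moreover, there is a homomorphism $\varepsilon_a:W_a\to\Z$ with
\[
\varepsilon_a(\mu_a)=\begin{cases}1&\text{if }\mu\in O,\\0&\text{otherwise.}\end{cases}
\]

\emph{Step 2: an integer for each letter.} Let $x$ be a letter, and let $A$ be a standard factor of rank $4$ not containing it. For $\mu,\nu\in\Sigma$, the lifts $s_\mu\circ R_x$ and $s_\nu\circ R_x$ lie in $T(x,A)$ by Lemma~\ref{lem:visible}. So on $A$, the function $c_{\mu\nu}\circ R_x$ is a word in labels of this tree. Each label either kills all primitive elements or is the restriction of a unique element of $\Sigma$.

It follows that for each basis element $a\in A$, the function $N\mapsto c_{\mu\nu}(R_x(a^N))$ lies in $W_a$. Its image under $\varepsilon_a$ is the signed number of labels in the word that come from $O$, which does not depend on $a$. Any two basis elements other than $x^{\pm1}$ lie in a common such $A$. So the integer
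\[
e(x)=\varepsilon_a\big(N\mapsto c_{\iota\kappa}(R_x(a^N))\big)
\]
is independent of $a\in X\setminus\{x^{\pm1}\}$.

\emph{Step 3: a relation for each basis element.} Fix $a\in X$. Taking the product over all letters other than $a^{\pm1}$, we have
\begin{equation}\label{eq:inner}
\prod_{x\ne a^{\pm1}}R_x(a^N)=\ad(a^{-N}).
\end{equation}
We evaluate $c_{\iota\kappa}$ on both sides and apply $\varepsilon_a$. On the left, we use the cocycle identity
\[
c_{\iota\kappa}(\Phi\Phi')=c_{\iota\kappa}(\Phi)\cdot s_\kappa(\Phi)\big(c_{\iota\kappa}(\Phi')\big).
\]
For $\Phi=R_x(a^N)$, the automorphism $s_\mu(\Phi)$ fixes $\mu(a^N)$, so
\[
s_\kappa(\Phi)\big(\mu(a^N)\big)=c_{\kappa\mu}(\Phi)\,\mu(a^N)\,c_{\kappa\mu}(\Phi)^{-1}.
\]
Thus applying $s_\kappa(R_x(a^N))$ to functions of $N$ sends each generator of $W_a$ to a conjugate of itself in $W_a$. This operation therefore preserves $W_a$ and $\varepsilon_a$. Hence the left side of \eqref{eq:inner} gives the sum of the $e(x)$ over $x\neq a^{\pm1}$.

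On the right, $\rho$ is trivial on inner automorphisms, so $s_\mu(\ad(a^{-N}))=\ad(\mu(a^{-N}))$. The right side thus gives $\varepsilon_a(\iota_a^{-1}\kappa_a)=-1$. We conclude that
\[
\sum_{x\ne a^{\pm1}}e(x)=-1\qquad\text{for every }a\in X.
\]
Adding these $n$ equations gives $(n-1)\sum_xe(x)=-n$. This is impossible, since $n-1$ does not divide $n$.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:nielsen}]
Suppose some Nielsen transformation has no positive power in $\ker\rho$. This holds in particular if $\rho$ is injective on $\Lambda$. Then $m\ge2$, and we take $E=F_m$. The set $\Sigma$ is nonempty, and $F$ acts on it freely and transitively by Lemma~\ref{lem:freeaction} and Proposition~\ref{prop:transitive}.

Choose $\iota\in\Sigma$, and let $K<F$ be the finite index subgroup preserving $E\cdot\iota$. The formula $\iota\cdot g=\iota(g)\cdot\iota$ defines $\iota$ on all of $K$. The homomorphism $\iota:K\to E$ is injective because the action of $F$ is free, and surjective because it is transitive.

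Let $G$ consist of those $\Phi$ in the domain of $\rho$ for which $\Psi\iota=\iota\Phi$ for some representative $\Psi$ of $\rho(\Phi)$. This is a finite index subgroup of $\Aut(F)$, and $G\cap F=K$. For arbitrary $\Phi$ in the domain and any representative $\Psi$ of $\rho(\Phi)$, transitivity gives $\Psi\iota\Phi^{-1}=\iota\cdot g$ for some $g\in F$. Then $\ad(g)\Phi\in G$, so $G$ surjects onto $\Lambda$.

For $\Phi\in G$, the identity $\Psi\iota=\iota\Phi$ holds on all of $K$. So $\rho(\Phi)$ is the outer class of $\iota\circ\Phi|_K\circ\iota^{-1}$, and $\rho$ is a covering homomorphism.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:ranks}]
The condition in (1) is necessary by Theorem~\ref{thm:main}. Conversely, let $K<F_n$ have index $d$, and let $G_0$ be its normalizer in $\Aut(F_n)$. The group $G_0/K$ embeds in $\Out(K)$, so it has a torsion-free subgroup of finite index. That subgroup injects into $\Out(F_n)$ with finite index image, since the kernel of $G_0/K\to\Out(F_n)$ is finite.

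If $G$ surjects onto $\Out(F_n)$, then $[\Aut(F_n):G]=[F_n:G\cap F_n]$. So (2) follows from Theorem~\ref{thm:main}.

For (3), we have $d>1$, and $F_n$ acts transitively on the $d$ cosets of $G$. Hence the subgroup $\operatorname{SAut}(F_n)$ of automorphisms of determinant one acts nontrivially on $d$ points. Baumeister--Kielak--Pierro \cite{BKP} give a lower bound, exponential in $n$, for the size of any set on which this group acts nontrivially.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:infinite}]
The group $\Aut(F_m)$ embeds in $\Out(F_{m+1})$ as a subgroup fixing a nontrivial conjugacy class. The image of a covering homomorphism fixes no such class, since $\Out(F_n)$ contains elements with no nontrivial periodic conjugacy class. So the first statement follows from Theorem~\ref{thm:main}.

For the second, we may take $\G$ to be a tree with loops attached. A finitely generated subgroup of $\Map_c(\G)$ is supported on a finite connected subgraph $\Delta$, which we enlarge until its complementary components are infinite. The classes supported on $\Delta$ form the mapping class group of $\Delta$ relative to its frontier \cite[Section 6]{DHK}, and this frontier is nonempty. Attaching a loop at each frontier point and taking one of these points as the basepoint embeds this group in some $\Aut(F_m)$. Finite index subgroups of $\Out(F_n)$ are finitely generated, so the first statement applies.
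\end{proof}

\end{document}
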